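\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\emb}{\textup{emb}}
\newcommand{\map}{\textup{map}}
\newcommand{\Top}{\textup{Top}}
\newcommand{\Disc}{\textup{Disc}}
\DeclareMathOperator*{\holim}{holim}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}

\title{Occupants in the Kervaire sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Sigma$ be a smooth homotopy sphere of dimension $d=4j+1\geq 5$. We show that $\Sigma$ is diffeomorphic to $S^d$ if stage $d+6$ of the Goodwillie--Weiss tower for embeddings of $\Sigma$ in $S^d$ is nonempty. In particular, framed configuration spaces detect the Kervaire sphere whenever it is exotic. These are the dimensions left open by Krannich and Kupers. The proof uses the calculus of complements of Tillmann and Weiss to turn a point of the tower into families of knots of codimension three.
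\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Let $\Sigma$ be a smooth homotopy sphere of dimension $d\geq5$. We ask whether its smooth structure can be seen by finitely many occupants, an occupant being a disk embedded in $\Sigma$. Let $\Disc_{\leq k}$ be the topological category of disjoint unions of at most $k$ copies of $\R^d$ and smooth embeddings. The presheaf $\emb(-,\Sigma)$ on $\Disc_{\leq k}$ is the \textit{$k$-truncated $\Disc$-presheaf} of $\Sigma$. It consists of the framed configuration spaces of at most $k$ points, together with the maps which forget and split points. The derived space of maps from the presheaf of $\Sigma$ to that of $S^d$ is the stage $T_k\emb(\Sigma,S^d)$ of the Goodwillie--Weiss tower \cite{BW}. In codimension zero the convergence theorem for this tower does not apply.

Knudsen and Kupers \cite{KnK} found exotic spheres which the tower detects. For $d\not\equiv1$ mod $4$, Krannich and Kupers \cite{KrK} showed that the truncated presheaves distinguish $\Sigma$ from $S^d$ exactly if $\Sigma$ does not bound a parallelizable manifold. In particular, they do not see the Milnor spheres. The dimensions $d\equiv1$ mod $4$ remained open. There the spheres which bound parallelizable manifolds are $S^d$ and the Kervaire sphere \cite{KM}. It turns out that the Kervaire sphere behaves differently from the Milnor spheres.

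\begin{thm}\label{main}
Let $\Sigma$ be a homotopy sphere of dimension $d=4j+1\geq5$ and let $k\geq d+6$. If $T_k\emb(\Sigma,S^d)$ is nonempty, then $\Sigma$ is diffeomorphic to $S^d$.
\end{thm}

An equivalence of truncated presheaves is a point of $T_k\emb(\Sigma,S^d)$. So we get the following consequence.

\begin{thm}\label{presheaf}
In the same dimensions, $\Sigma$ and $S^d$ are diffeomorphic if and only if their $(d+6)$-truncated $\Disc$-presheaves are equivalent.
\end{thm}

The Kervaire sphere is exotic for all $d=4j+1$ other than $1,5,13,29,61,125$, by \cite{Browder,HHR}. For example, the $9$-dimensional one is detected by configurations of at most $15$ points. We do not claim that the number $d+6$ is optimal. Together with \cite{KrK}, Theorem \ref{presheaf} says which homotopy spheres of dimension $\geq5$ have the same truncated presheaves as the standard sphere for all finite $k$: apart from $S^d$, exactly those of dimension $d\equiv3$ mod $4$ which bound parallelizable manifolds.

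Our starting point is the idea of Tillmann and Weiss \cite{TW} and Tillmann \cite{Til} that, in codimension at least three, the complement of a subspace is an analytic functor of the subspace. Hence it can be recovered from the complements of finite sets of occupants. We thicken the target $S^d$ by a vector space $W$ of dimension at least three. Then a point of $T_k\emb(\Sigma,S^d)$ gives an actual knot $\Sigma\to S^{d+\dim W}$, and the calculus of complements provides a Seifert structure on it. The construction respects the symmetries of $W$. So it gives \textit{families} of knots, one for each vector bundle $W$ of the kind we need.

For such a family over $B$, in codimension $c$, we define a class $\alpha\in H^{2c-4}(B;\F)$. It measures how two parallel Seifert surfaces link. Let $L$ be the tautological line bundle over $\RP^2$ and let $W=\R^2\oplus L$. We prove two statements.
\begin{enumerate}
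\item If $\Sigma$ is the Kervaire sphere and is exotic, then every family over $\RP^2$ with this $W$ has $\alpha\neq0$.
\item The family which comes from a point of $T_k\emb(\Sigma,S^d)$ has $\alpha=0$.
\end{enumerate}

The class $\alpha$ is built from the quadratic functions of Browder and Brown \cite{Browder,Brown}. Statement (1) is modelled on Levine's theorem \cite{Levine} that the Alexander polynomial of a knot of codimension two determines the Kervaire invariant of a Seifert surface. Configuration spaces are known to see the Alexander polynomial \cite{Wat} and the trace of Whitehead torsion \cite{NS}, and these results suggested the use of a linking class. The proof of (2) is an Euler class argument of the kind familiar from the Borsuk--Ulam theorem.

\medskip
\textbf{Outline:} Section \ref{calc} recalls what we need from manifold calculus. Section \ref{back} contains two lemmas on quadratic functions and the input from surgery and concordance theory. In section \ref{seif} we define Seifert families and the class $\alpha$. In section \ref{conc} we show that concordances do not change $\alpha$ and deduce (1). In section \ref{mainsec} we construct an analytic functor, prove (2) and finish the proof of Theorem \ref{main}.

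\medskip
\textbf{Notation:} Throughout, $d=4j+1\geq5$ and $e=d+1$. For a codimension $c$ we put $n=d+c$. We fix a homeomorphism $h:\Sigma\to S^d$. Cohomology has coefficients in $\F$ unless others are named, and $x\in H^1(\RP^2)$ is the generator. The letter $\Sigma$ never denotes a suspension.

\section{Manifold calculus}\label{calc}

A contravariant functor $F$ from open subsets of $\Sigma$ to spaces is \textit{good} if it turns isotopy equivalences into weak equivalences and increasing unions into homotopy limits. The space $T_kF(\Sigma)$ is the homotopy limit of $F$ over the open subsets which are diffeomorphic to a disjoint union of at most $k$ open disks.

Let $P\subset\Sigma$ be a compact submanifold of codimension zero. Let $Q_0,\dots,Q_r$, with $r\geq1$, be disjoint handles in $\Sigma$ of indices $q_0,\dots,q_r$, attached to $P$. For $S\subset\{0,\dots,r\}$ we write $P_S=P\cup\bigcup_{i\in S}Q_i$. For $\rho>d$, the functor $F$ is \textit{$\rho$-analytic with excess $s$} if all the cubes $S\mapsto F(\textup{int}\,P_S)$ are $(s+\sum_i(\rho-q_i))$-cartesian.

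\begin{thm}[{\cite[Thm.~2.3]{GW}}]\label{GWthm}
If $F$ is good and $\rho$-analytic with excess $s$, then $F(\Sigma)\to T_kF(\Sigma)$ is $(s+(k+1)(\rho-d))$-connected for $k\geq1$.
\end{thm}

Let $c\geq3$ and put $\sigma=\sum_i(n-q_i-2)$.

\begin{thm}[{\cite[Thm.~C]{GK}}]\label{GKthm}
The cube $S\mapsto\emb(P_S\times D^c,S^n)$ is $(3-n+\sigma)$-cartesian.
\end{thm}

The next lemma is the estimate behind \cite{TW,Til}.

\begin{lem}\label{compl}
Let $P_{\{0,\dots,r\}}$ be smoothly embedded in $S^n$ and put $X_S=S^n\setminus P_S$. A face of the cube $X$ which is spanned by a nonempty set $J$ of directions is $(1+\sum_{i\in J}(n-q_i-2))$-cartesian.
\end{lem}
\begin{proof}
Every $2$-face is the square of an open cover by two sets, so the cube is strongly cocartesian. By general position the edges in direction $i$ are $(n-q_i-1)$-connected. Now apply the higher Blakers--Massey theorem \cite[2.3]{Goo}.
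\end{proof}

We also use the usual rules for cubes \cite[1.6, 1.18]{Goo}. A map of cubes is $l$-cartesian if and only if all its cubes of homotopy fibers are. If a map of cubes and its target are $l$-cartesian, so is its source. If the source is $l$-cartesian and the target is $(l+1)$-cartesian, then the map is $l$-cartesian.

\section{Background}\label{back}

\subsection{Quadratic functions}

Let $K_m=K(\F,m)$ with $m\geq2$. The stable homotopy group $\pi_i^s(K_m)$ is zero for $m<i<2m$, and $\pi^s_{2m}(K_m)\cong\F$ is generated by
\[
g_m:\ S^{2m}\xrightarrow{\ \zeta\ }S^m\times S^m\xrightarrow{a+b}K_m ,
\]
see \cite[\S1]{Brown}. Here $a$ and $b$ are the generators of $H^m$ from the two factors, and $\zeta$ is the stable splitting of the top cell which is killed by both projections.

\begin{defi}
Let $B$ be a finite complex, $X$ a based space and $\xi:S^i\wedge B_+\to X$ a stable map, where $m<i\leq2m$. For $\lambda\in\tilde H^m(X)$, let
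\[
q_\xi(\lambda)\in H^{2m-i}(B)
\]
be the first obstruction to a nullhomotopy of the stable map $\lambda\xi:S^i\wedge B_+\to K_m$.
\end{defi}

\begin{lem}\label{quad}
\begin{enumerate}
\item $q_\xi(\lambda+\mu)=q_\xi(\lambda)+q_\xi(\mu)+\xi^*(\lambda\mu)$.
\item If $\dim B\leq2m-i$ and $m+1<i$, then $q_{1\wedge\xi}(x\times\lambda)=x^2\times q_\xi(\lambda)$ in the cohomology of $\RP^2\times B$.
\item If $\xi:S^{2r}\to X$ and $\xi':S^{2r}\to X'$ are stable maps and $y,y'$ are classes of degree $r$, then $q_{\xi\wedge\xi'}(y\times y')=0$.
\end{enumerate}
\end{lem}
\begin{proof}
Stably, $K_m\times K_m$ splits as $K_m\vee K_m\vee(K_m\wedge K_m)$. On the bottom cell of the third summand, the addition of $K_m$ is $g_m$. This gives (1).

In (2), the left-hand side depends only on the stable map $\lambda\xi$. That map factors through the wedge of the top cells, on each of which it is a multiple of $g_m$. So we may assume $\xi=\zeta$ and $\lambda=a+b$. The classes $x\times a$ and $x\times b$ have $q=0$, because the projections kill $\zeta$. By (1), their sum has $q=x^2$.

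In (3) we may likewise assume that $y\times y'=(a+b)\times(a'+b')$. Each of the four monomials has $q=0$, and exactly two pairs of monomials have a nonzero product. Now use (1).
\end{proof}

In the square $I^2$ let $E^+=(0\times I)\cup(I\times1)$ and let $E^-$ be its mirror image in the diagonal. They meet in the corners $(0,0)$ and $(1,1)$.

\begin{lem}\label{square}
Let $(X;A^+,A^-)$ be a based CW triad. Let $\xi:S^i\wedge B_+\wedge I^2_+\to X$ be a stable map of triads, with $E^\pm$ going to $A^\pm$, and let $\xi_0,\xi_1$ be its restrictions to the two corners. Let $G^\pm$ be reduced cocycles of degree $m+1$ which vanish on $A^\pm$. Suppose that $G^++G^-=\delta\eta$, and let $\lambda$ be the class of $\eta$ on $A^+\cap A^-$. Then
\[
q_{\xi_0}(\lambda)+q_{\xi_1}(\lambda)=\xi^*(G^+G^-),
\]
where $G^+G^-$ is regarded as a class in $H^{2m+2}(X,A^+\cup A^-)$.
\end{lem}
\begin{proof}
The triples $(G^+,G^-,\eta)$ on the standard simplices form a simplicial model of $K_{m+1}$. The two subsets $\{G^\pm=0\}$ are contractible and meet in $K_m$. The inclusion of their union is the evaluation map $S^1\wedge K_m\to K_{m+1}$. Its homotopy fiber is the join $K_m*K_m$. So its cofiber $Y$ is $(2m+1)$-connected and has $\pi_{2m+2}(Y)\cong\F$.

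The universal product $G^+G^-\in H^{2m+2}(Y)$ is nonzero, since it maps to the square of the fundamental class of $K_{m+1}$. The connecting map $\pi^s_{2m+2}(Y)\to\pi^s_{2m}(K_m)$ is onto, since $\pi^s_{2m+1}(K_{m+1})=0$. Hence it is bijective. Our data give a stable map $S^{i+2}\wedge B_+\to Y$ whose composition with the connecting map is $\pm\lambda\xi_0\pm\lambda\xi_1$. It remains to compare the first obstructions.
\end{proof}

\subsection{Surgery and concordances}

Let $\mathcal S$ be the topological structure space of $D^e\times S^2$ relative to the boundary. It classifies bundles of compact topological manifolds with a fiber homotopy equivalence to $D^e\times S^2$ which is a homeomorphism on the boundary. See \cite{WW} for this space and for its block version $\tilde{\mathcal S}$. Restricting the normal invariant to $D^e\times\{\textup{point}\}$, we get a map
\[
\nu:\mathcal S\to\Omega^e(G/\Top).
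\]

\begin{prop}\label{fiber}
Let $C\in\mathcal S$ be a smooth manifold. The homotopy fiber of $\nu$ through $C$ is simply connected. Every element of its second homotopy group is the bundle over $S^2$ obtained by clutching with the upper ends of a loop of smooth concordances of $C$.
\end{prop}
\begin{proof}
By topological surgery, $\tilde{\mathcal S}$ is the homotopy fiber of the surgery obstruction map on $\Omega^e\map(S^2,G/\Top)$. This map restricts to an equivalence on $\Omega^{e+2}(G/\Top)$. Hence $\tilde{\mathcal S}\to\Omega^e(G/\Top)$ is an equivalence. So the homotopy fiber of $\nu$ is the quotient of the block homeomorphisms of $C$ by the homeomorphisms, both relative to the boundary.

Write $\mathcal C$ for the space of concordances. Hatcher's spectral sequence \cite[\S2]{Hat} has $E^1_{pq}=\pi_q\mathcal C^{\Top}(C\times I^p)$ and converges to $\pi_{p+q+1}$ of this quotient. For a smooth compact manifold $M$ of dimension at least $5$, the map $\mathcal C^{\textup{Diff}}(M)\to\mathcal C^{\Top}(M)$ is $1$-connected \cite{BL,Hat}. If $M$ is simply connected, then $\mathcal C^{\textup{Diff}}(M)$ is connected \cite{Cerf}. Therefore $E^1_{p0}=0$ for all $p$, and $\pi_1\mathcal C^{\textup{Diff}}(C)$ maps onto $E^1_{01}$. Both claims follow.
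\end{proof}

We recall from \cite{KM,KS} that $\pi_i(G/\Top)$ is $\F$, $0$, $\Z$ for $i=e,e+1,e+2$. For $i\geq5$, the group $\pi_i(\Top/O)$ is the group $\Theta_i$ of homotopy spheres, and the image of $\pi_{i+1}(G/\Top)$ in it is $bP_{i+1}$. The group $bP_{e+2}$ is cyclic of even order. By Brumfiel's theorem \cite{Bru} it is a direct summand of $\Theta_{e+1}$.

\begin{lem}\label{inj}
If the Kervaire sphere of dimension $d$ is exotic, then
\[
[S^e\wedge\RP^2_+,\,G/\Top]\to[S^e\wedge\RP^2_+,\,B(\Top/O)]
\]
is injective.
\end{lem}
\begin{proof}
We have $S^e\wedge\RP^2_+\simeq S^e\vee(S^{e+1}\cup_2D^{e+2})$. On the first summand the homomorphism is $\F\to\Theta_d$, which is injective by assumption. On the second summand the source is $\pi_{e+2}(G/\Top)/2$. It maps to the subgroup $\Theta_{e+1}/2$ of the target, and it does so injectively by Brumfiel's theorem.
\end{proof}

\section{Seifert families}\label{seif}

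\subsection{Definitions}

Let $2\leq c\leq4$. Let $U$ be a euclidean vector bundle of rank $c-1$ over a finite complex $B$ and put $W=\R\oplus U$. Our model is the unit sphere bundle
\[
S^d*S(W)\subset\R^e\oplus\R\oplus U
\]
with coordinates $(z,t,u)$. A \textit{tube} is a subset of the form $\{|(t,u)|<\delta\}$.

\begin{defi}
A \textit{Seifert family} is a bundle $\bS\to B$ of topological $n$-spheres with a fiberwise map $\Phi:\bS\to S^d*S(W)$ which is a homeomorphism over some tube. We write $\cN\subset\bS$ for the preimage of such a tube.

It is a \textit{smooth family for $\Sigma$} if $\bS$ has fiberwise smooth structures, diffeomorphic to the standard one, and if on the tube $\Phi^{-1}$ is the composition of $h^{-1}\times\textup{id}$ with a fiberwise smooth embedding of $\Sigma\times\{w\in W:|w|<\delta\}$.
\end{defi}

The map $\Phi$ has degree $\pm1$, so it is a fiber homotopy equivalence. Let $C\subset\bS$ be the complement of a thin tube. Then $\Phi$ maps $C$ to $D^e\times S(W)$, homeomorphically on the boundary. We write $p:C\to S(W)$ for the second component. The preimages under $p$ play the role of Seifert surfaces.

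For $c\geq3$ the fibers of $C$ are simply connected, and $C\to D^e\times S(W)$ is a fiber homotopy equivalence by Alexander duality. Conversely, we can glue the tube to any such fiber homotopy equivalence and get a Seifert family. So for $c=3$ and trivial $U$, Seifert families are classified by $\mathcal S$.

\subsection{The linking class}\label{link}

We put $m=n-1$, $\bV=\bS\times_B\bS$ and
\[
\bD=\{(y,y'):\Phi(y)=\Phi(y')\},\qquad
\bA=\{(y,y'):y\in\cN\text{ or }y'\in\cN\}.
\]
The set $\bD$ contains the diagonal $\Delta$, and the two agree inside $\bA$. In $H^n(\bV,\bV\setminus\bD)$, consider the sum of the Thom class of $\Delta$ and the pullback of the Thom class of the diagonal of the model. It restricts to zero in $H^n(\bA,\bA\setminus\bD)$, and $H^{n-1}(\bA,\bA\setminus\bD)=0$. So it has a unique lift
\[
\theta\in H^n(\bV,\bA\cup(\bV\setminus\bD)).
\]
The fibers of $(\bS,\cN)$ have no cohomology below degree $e$. Hence
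\begin{equation}\label{vanish}
H^i(\bV,\bA)=0\qquad\text{for }i<2e .
\end{equation}
Since $n<2e$, there is a unique class
\[
\lambda\in H^m(\bV\setminus\bD,\bA\setminus\bD)
\]
with coboundary $\theta$. We call it the \textit{linking class}.

For small $\epsilon>0$ let $N_\pm=\Phi^{-1}\{|u|\leq\epsilon,\ \pm t\geq\epsilon\}$. These are thickenings of two opposite Seifert surfaces, and $N_+\times_BN_-$ misses $\bD$. Let $R$ be the mapping cone of the inclusion of $(N_+\times_BN_-)\cap\bA$ in $N_+\times_BN_-$. Collapsing along the coordinate $u$ in both factors gives maps
\[
\bS_b\wedge\bS_b\to S^{U_b}\wedge S^{U_b}\wedge R,\qquad b\in B.
\]
We use $\Phi$ to identify $\bS_b$ with $S^e\wedge S^{U_b}$ up to fiber homotopy. After cancelling $S^{U_b}\wedge S^{U_b}$, we are left with a stable map $\xi:S^{2e}\wedge B_+\to R$.

\begin{defi}
We set $\alpha(\Phi)=q_\xi(\lambda)\in H^{2c-4}(B)$.
\end{defi}

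This class is unchanged if $\delta$ and $\epsilon$ are made smaller, and it is natural under pullback. In particular, homotopic families have the same class.

\subsection{Suspension}

Let $L$ be a line bundle over $B$ and let $c\leq3$. The fiberwise join $\Phi*S(L)$ is a Seifert family for $U\oplus L$. We call it the \textit{suspension} of $\Phi$ by $L$.

\begin{lem}\label{susp}
\begin{enumerate}
\item The suspension by a trivial line bundle has $\alpha=0$.
\item Let $\dim B\leq2c-4$. Pull $\Phi$ back to $\RP^2\times B$ and suspend it by the tautological line bundle of $\RP^2$. The resulting family has the class $x^2\times\alpha(\Phi)$.
\end{enumerate}
\end{lem}
\begin{proof}
We mark the data of the suspension with a prime. Away from $S(L)$, the map $\Phi'$ is the product of $\Phi$ with the identity of $L$. There $\theta'$ is the product of $\theta$ with the Thom class of the diagonal of $L$, by the uniqueness of the lift. So $\theta'$ restricts to $w_1(L)\theta$ on $\bV$. By (\ref{vanish}), the class $\lambda'$ restricts to $w_1(L)\lambda$.

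We may take $N'_\pm$ to be the product of $N_\pm$ with a disk bundle of $L$. Then $R'\simeq R$. The new collapse is the old one smashed with the identity of $S^L\wedge S^L$, so $\xi'\simeq\xi$. Hence $\alpha(\Phi')=q_\xi(w_1(L)\lambda)$. Now (1) is clear, and (2) follows from Lemma \ref{quad}(2).
\end{proof}

\subsection{The Brieskorn knot}

Put $r=e/2$. The link of $z_0^3+z_1^2+\dots+z_r^2=0$ in $S^{d+2}$ is the Kervaire sphere. Its complement is fibered over the circle. The page is $(r-1)$-connected and its middle homology has rank two \cite[\S\S6--9]{Mil}.

Let $\Sigma$ be this link. On a tubular neighborhood, framed by the pages, we define $\Phi_K$ by $h\times\textup{id}$. On the rest we use the fibration to $S^1$ together with any extension of the boundary values to a map into $D^e$. This gives a smooth family $\Phi_K$ for $\Sigma$ over a point, with $c=2$.

\begin{lem}\label{bries}
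We have $\alpha(\Phi_K)=1$.
\end{lem}
\begin{proof}
Let $M_\pm$ be two opposite pages. Then $R\simeq(M_+/\partial M_+)\wedge(M_-/\partial M_-)$, and $\xi$ is the smash product of the two Pontryagin--Thom maps. Choose symplectic bases $y_1,y_2$ and $y'_1,y'_2$ of the middle cohomology groups. For degree reasons $\lambda=\sum s_{il}\,y_i\times y'_l$.

Let $\gamma$ and $\gamma'$ be $r$-cycles in $M_+$ and $M_-$. By the definition of $\theta$, the value of $\lambda$ on $\gamma\times\gamma'$ is the linking number of $\gamma$ and $\gamma'$ plus that of their images under $\Phi_K$. The images lie in disjoint disks, so the second term is zero. The page $M_-$ is a deformation retract of the complement of $M_+$. By Alexander duality the matrix $(s_{il})$ is invertible. Parts (1) and (3) of Lemma \ref{quad} give
\[
\alpha(\Phi_K)=s_{11}s_{22}+s_{12}s_{21}=1. \qedhere
\]
\end{proof}

\section{Families of codimension three}\label{conc}

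In this section $c=3$. We show first that $\alpha$ vanishes on the classes described in Proposition \ref{fiber}.

\subsection{Concordance lemma}

\begin{lem}\label{conclem}
Let $C$ be the complement in a smooth Seifert family over a point. The Seifert family over $S^2$ which is determined by a loop of smooth concordances of $C$ has $\alpha=0$.
\end{lem}
\begin{proof}
Let $B=S^2$. We extend the concordances by the identity over the tube. Clutching gives a smooth bundle $Z\to B$ with fiber $S^n\times I$, which is trivialized along $\partial_0Z$ and along $\cN\times I$. Choose a fiberwise map $\Phi:Z\to S^n\times I$ which extends the given map on $\partial_0Z$. We require that it is a product over the tube and over collars of the two ends, and that $p$ is smooth. Its restriction $\Phi_0$ to $\partial_0Z$ is a constant family, so $\alpha(\Phi_0)=0$. The family in question is $\Phi_1$.

Define $\bV=Z\times_BZ$, $\bD$, $\bA$ and $\theta$ as in section \ref{link}. Now $\theta$ has degree $n+1$, and (\ref{vanish}) still holds. Let $\tau$ be the involution which exchanges the factors, and put
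\[
A^+=(\partial_0Z\times_BZ)\cup(Z\times_B\partial_1Z),\qquad A^-=\tau A^+.
\]
Then $A^+\cap A^-$ is the union of the two corners $\partial_iZ\times_B\partial_iZ$. The pair $(Z,\partial_0Z\cup(\cN\times I))$ is fiberwise acyclic, so
\begin{equation}\label{acyc}
H^*(\bV,\bA\cup A^+;\Z)=0 .
\end{equation}

\medskip
\textit{Step 1: The class $\alpha(\Phi_1)$ is a cup product.}
All cochains in this step vanish on $\bA$. The set $\bD$ meets $A^+$ only in the corners, and collars push $A^+$ off the corners. So $\theta$ has a representative $\theta^+$ which vanishes on $A^+$ and outside $\bD$. The cocycle $\theta^-=\tau^*\theta^+$ also represents $\theta$. Hence $\theta^++\theta^-=\delta\kappa$ for some $\kappa$ which vanishes outside $\bD$.

On the corners $\kappa$ is a cocycle. Its class corresponds to the restriction of $\theta$ to $A^+\cup A^-$ under the Mayer--Vietoris isomorphism for cohomology with supports in $\bD$. Near the $i$-th corner, $(\bV,\bD)$ is the product of the corresponding pair for $\Phi_i$ with a quadrant and its diagonal. It follows that $\kappa$ represents the class $\theta$ of $\Phi_i$ there.

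By (\ref{acyc}) we can write $\theta^+=\delta G^+$, where $G^+$ vanishes on $A^+$. Put $G^-=\tau^*G^+$. By (\ref{vanish}) the cocycle $G^++G^-+\kappa$ is a coboundary $\delta\eta$. Outside $\bD$, the $G^\pm$ are cocycles with $G^++G^-=\delta\eta$. On the $i$-th corner we have $\delta\eta=\kappa$, so $\eta$ represents the linking class of $\Phi_i$.

The collapse construction for $Z$ gives a stable map of triads $\xi:S^{2e}\wedge B_+\wedge I_+^2\to R$, which restricts at the corners to the maps used for $\Phi_0$ and $\Phi_1$. Lemma \ref{square} shows that $\alpha(\Phi_1)=\xi^*(G^+G^-)$.

Let $Z'\subset Z$ be the complement of a tube which is thinner than $\cN\times I$. For $v$ in the sphere $S(W)=S^2$, let $o_v$ be the Thom class of the point $v$. The product $G^+G^-$ vanishes on the boundary of $Z'\times_BZ'$. So for $v\neq v'$ we can define
\[
J=\big\langle G^+G^-\cdot(p\times p)^*(o_v\times o_{v'}),\,[Z'\times_BZ']\big\rangle\in\F .
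\]
This number does not depend on $(v,v')$, because the space of pairs of distinct points in $S^2$ is connected. If $v$ and $v'$ are the two poles, it is the value of $\xi^*(G^+G^-)$ on $[B]$. We have to show that $J=0$.

\medskip
\textit{Step 2: The class $G^+$ extends to the complement of the diagonal.}
Let $\bD^+\subset\bV$ be the preimage under $\Phi\times\Phi$ of the set
\[
\{((y,s),(y,s')):y\in S^n,\ s\geq s'\}.
\]
The inclusion of $\{s<s'\}$ in $I^2$ is a homotopy equivalence. So the cohomology of $(S^n\times I)^2$ with supports in the displayed set is zero. For the same reason, removing $\bD^+$ does not change the cohomology of $\bA$. It does not change the cohomology of $A^+$ or of $\bA\cap A^+$ either, since it meets them only in the corners. Put $A_1=(\bA\cup A^+)\setminus\bD^+$. By (\ref{acyc}) we get $H^*(\bV,A_1;\Z)=0$.

All manifolds in this proof are orientable. So there is a unique class
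\[
\beta\in H^n(\bV\setminus\Delta,A_1;\Z)
\]
whose coboundary is the Thom class of $\Delta$. The Thom class of the model diagonal is zero in cohomology with supports in the displayed set. Hence $G^+$ and the reduction of $\beta$ have the same coboundary in $H^{n+1}(\bV,\bV\setminus\bD^+)$. So they agree in $H^n(\bV\setminus\bD^+,A_1)$. Since $p(y)=p(y')$ on $\bD^+$, we may replace $G^+G^-$ by $\beta\cdot\tau^*\beta$ in the formula for $J$.

\medskip
\textit{Step 3: The number $J$ is even.}
Choose a regular value of $p$ on $Z'$ and on its boundary faces, and a small disk $D\subset S^2$ about it. Then $p^{-1}(D)\cong Y\times D$, where $Y$ is a compact manifold of dimension $n+1$. Let $D_0$ be a smaller concentric disk and choose $v\neq v'$ in its interior.

Remove from $\bV$ an invariant tubular neighborhood of $\Delta$, so thin that it misses the support of $(p\times p)^*(o_v\times o_{v'})$. Its frontier is the vertical unit tangent bundle $\mathcal T\to Z$, with fiber $S^n$, and $\tau$ acts on it by the antipodal map. Over $\partial Z$, the set $A^+$ cuts out the hemisphere opposite to the vector $\partial/\partial s$. Over the tube, $A_1$ cuts out the complement of this vector. So over $\partial Z'$ the class $\beta$ is the Thom class of the section $\partial/\partial s$ of $\mathcal T$.

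The restriction of $\beta$ to $\mathcal T$ is a section of a bundle whose fiber is the space of maps $S^n\to K(\Z,n)$ of degree one. This space is a $K(\Z,n)$. The map from $S^n$ to it which sends a point to its Thom class is $(n+1)$-connected. Since $\dim Y=n+1$, obstruction theory extends $\partial/\partial s$ to a section $\chi$ of $\mathcal T$ over $p^{-1}(D)$ such that $\beta$ is the Thom class of $\chi$, relative to $\partial Z'$. Thus $\beta$ lifts to a class relative to
\[
A_2=A_1\cup\big(\mathcal T|_{p^{-1}(D)}\setminus\chi\big).
\]

Let $X$ be the compact manifold obtained from $Z'\times_BZ'$ by removing the neighborhood of $\Delta$. The involution $\tau$ is free on $X$. Let $o\in H^2(S^2,S^2\setminus D_0)$ be the generator and let $\omega$ be the product of $\beta$ with the pullback of $o$ along the first factor. It is a class relative to
\[
X'=(X\cap A_2)\cup\{(y,y')\in X:p(y)\notin D_0\}.
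\]
We claim that $X'\cup\tau X'$ contains $\partial X$. The end faces lie in $A^+\cup A^-$. The side faces lie in $\bA\setminus\Delta$, where $\bD^+$ and $\tau\bD^+$ are disjoint. On the part of $\mathcal T$ where both $p(y)$ and $p(y')$ are in $D_0$, we use that $\chi$ and $-\chi$ are disjoint. This proves the claim.

Both $o_v$ and $o_{v'}$ map to $o$, so $J=\langle\omega\cdot\tau^*\omega,[X]\rangle$. The product $\omega\cdot\tau^*\omega$ is pulled back from $(X/\tau,\partial X/\tau)$. Indeed, it is represented by an equivariant map from $X/\partial X$ to $K_{n+2}\wedge K_{n+2}$, and the bottom class of this smash product extends over the Borel construction. The double cover $X\to X/\tau$ has even degree, so $J=0$.
\end{proof}

\subsection{Families over the projective plane}

Let $L$ be the tautological line bundle over $\RP^2$.

\begin{prop}\label{rigid}
Suppose that $\Sigma$ is the Kervaire sphere and that it is exotic. Then every smooth family $\Phi$ for $\Sigma$ over $\RP^2$ with $U=\R\oplus L$ has $\alpha(\Phi)=x^2$.
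\end{prop}
\begin{proof}
Let $\Phi'$ be the suspension by $L$ of the constant family $\Phi_K$. It is a smooth family for $\Sigma$ with the same $U$. By Lemmas \ref{susp} and \ref{bries} we have $\alpha(\Phi')=x^2$. We compare $\Phi$ with $\Phi'$.

The map $C\to D^e\times S(W)$ of a Seifert family has a fiberwise normal invariant, relative to the boundary. Restricting it along the north pole of $S(W)$, we get an element
\[
\nu(\Phi)\in[S^e\wedge\RP^2_+,\,G/\Top].
\]
For a smooth family, the vertical tangent bundles of $C$ and of $D^e\times S(W)$ are vector bundles. So the image of the normal invariant in $B(\Top/O)$ is the obstruction to making their identification over the boundary linear. That identification is induced by $h\times\textup{id}:\Sigma\times S(W)\to S^d\times S(W)$. Hence the image of $\nu(\Phi)$ is pulled back from the class of $\Sigma$ in $\pi_eB(\Top/O)$. The same holds for $\Phi'$. By Lemma \ref{inj} we get $\nu(\Phi)=\nu(\Phi')$.

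Let $\mathcal M$ be the classifying space for Seifert families with $c=3$. The bundle $U$ and the invariant $\nu$ define a map
\[
\mathcal M\to BO(2)\times\Omega^e(G/\Top),
\]
whose homotopy fibers are those of $\nu:\mathcal S\to\Omega^e(G/\Top)$. The classifying maps of $\Phi$ and $\Phi'$ become homotopic in the target. By Proposition \ref{fiber}, after a homotopy they agree outside a disk in $\RP^2$, and on this disk they differ by a loop of smooth concordances. Since $\alpha$ is natural, it is given by a homomorphism on $H_2(\mathcal M;\F)$. So $\alpha(\Phi)-\alpha(\Phi')$ is its value on the corresponding family over $S^2$. This value is zero by Lemma \ref{conclem}.
\end{proof}

\section{The main theorem}\label{mainsec}

Now $\Sigma$ is any homotopy sphere of dimension $d$. We construct a functor whose value on $\Sigma$ parametrizes smooth Seifert families, and which receives a natural map from $\emb(-,S^d)$.

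\subsection{An analytic functor}

Let $W$ be a euclidean vector space of dimension $c\geq3$ and identify $S^d*S(W)$ with $S^n$. Let $P\subset\Sigma$ be a compact submanifold of codimension zero. We write the points of the join $P*S(W)$ as $(ty,w)$ with $y\in P$, $t\geq0$ and $t^2+|w|^2=1$. The join is the union of the closed tube $\{|w|\leq\frac12\}\cong P\times D^c$ and of $\textup{cone}(P)\times S(W)$.

\begin{defi}
Let $F_W(P)$ be the space of continuous maps
\[
H:P*S(W)\to S^d*S(W)
\]
which restrict to a smooth embedding of the closed tube and satisfy $H^{-1}(H(P))=P$. We use the $C^\infty$ topology on the tube and the compact-open topology elsewhere. For an open set $O\subset\Sigma$ we put
\[
F_W(O)=\holim_{P\subset O}F_W(P).
\]
\end{defi}

The passage to a homotopy limit over compact subsets is taken from \cite{TW,Til}. The group $O(W)$ acts on $F_W$ by conjugation. Joining with the identity of $S(L)$, for a line $L$, gives an equivariant transformation $F_W\to F_{W\oplus L}$. Joining with the identity of $S(W)$ gives a transformation
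\begin{equation}\label{unit}
\emb(-,S^d)\to F_W .
\end{equation}
It lands in the fixed points of $O(W)$ and commutes with $F_W\to F_{W\oplus L}$.

\begin{lem}\label{good}
The functor $F_W$ is good. The maps $F_W(P)\to F_W(\textup{int}\,P)$ are weak equivalences.
\end{lem}
\begin{proof}
The condition on increasing unions holds by cofinality. On compact manifolds, $F_W$ is a continuous functor for all embeddings of codimension zero, by precomposition. So embeddings of open sets induce maps on $F_W$.

Let $f_t:O\to O'$ be an isotopy. Choose exhaustions $(P_i)$ of $O$ and $(P'_i)$ of $O'$ such that $f_t(P_i)\subset P_i'$ for all $t$. Then the $f_t$ induce a continuous family of maps from the tower $F_W(P'_i)$ to the tower $F_W(P_i)$. So $f_0$ and $f_1$ induce homotopic maps, and isotopy equivalences induce weak equivalences. For the last claim, exhaust $\textup{int}\,P$ by complements of collars.
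\end{proof}

\begin{lem}\label{anal}
The functor $F_W$ is $(n-2)$-analytic with excess $3-d-2c$. Consequently $F_W(\Sigma)\to T_kF_W(\Sigma)$ is $(k(c-2)+1-d-c)$-connected.
\end{lem}
\begin{proof}
We use the notation of section \ref{calc}. By isotopy extension, the restriction
\[
F_W(P_S)\to\emb(P_S\times D^c,S^n)
\]
is a fibration. The cube of bases is $(3-n+\sigma)$-cartesian by Theorem \ref{GKthm}. So it suffices to show that the cubes of fibers are $(\sigma+3-d-2c)$-cartesian.

Fix an embedding for $S=\{0,\dots,r\}$, and let $X_S$ be the complement of the image of $P_S\times0$. The fiber is the space of maps $\textup{cone}(P_S)\times S(W)\to X_S$ with given values on $P_S\times S(W)$. In other words, it is a homotopy fiber of
\begin{equation}\label{twocubes}
\map(S(W),X_S)\to\map(P_S\times S(W),X_S).
\end{equation}
By Lemma \ref{compl}, the cube on the left is $(\sigma+2-c)$-cartesian.

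The cube on the right fibers over the cube $\map(P\times S(W),X_S)$, which is $(\sigma+2-c-d)$-cartesian. A cube of fibers is a product of cubes $\mathcal G_0,\dots,\mathcal G_r$. Here $\mathcal G_i(S)$ is a point if $i\notin S$. If $i\in S$, it is the space of maps $Q_i\times S(W)\to X_S$ with given values over the attaching region of $Q_i$. The face of $X$ with $i\in S$ is $(1+\sigma-(n-q_i-2))$-cartesian by Lemma \ref{compl}, and the domain has relative dimension $q_i+c-1$. So $\mathcal G_i$ is $(\sigma+4-d-2c)$-cartesian. The same then holds for the right-hand cube in (\ref{twocubes}).

It follows that (\ref{twocubes}) is $(\sigma+3-d-2c)$-cartesian, as required. The last claim follows from Theorem \ref{GWthm}.
\end{proof}

\subsection{Knots recovered}

Let $\Gamma$ be a finite group which acts orthogonally on $U$, and let $W=\R\oplus U$ have dimension $3$ or $4$. Let $\tilde B$ be a finite free $\Gamma$-complex with quotient $B$. We also write $U$ and $W$ for the associated bundles over $B$.

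An equivariant map $\tilde B\to F_W(\Sigma)$ is a fiberwise map
\[
H:\Sigma*S(W)\to S^d*S(W)
\]
over $B$. By compactness, $H$ is a homeomorphism over the image of a thin tube. So it has degree $\pm1$, and by Alexander duality it induces a homology equivalence between the complements of the tubes. These are simply connected. Hence $H$ has a fiber homotopy inverse relative to a thin tube, which is unique up to such homotopies. We compose this inverse with $h*\textup{id}$ and get a smooth Seifert family for $\Sigma$ over $B$. This construction respects homotopies and pullbacks, and it turns $F_W\to F_{W\oplus L}$ into the suspension by $L$.

Now let $\phi\in T_k\emb(\Sigma,S^d)$ with $k\geq d+6$. By (\ref{unit}), $\phi$ determines a fixed point $\phi_W\in T_kF_W(\Sigma)$ for every $W$.

\begin{defi}
A \textit{realization} of $\phi$ over $(B,U)$ is an equivariant map $\tilde B\to F_W(\Sigma)$ whose composition with $F_W(\Sigma)\to T_kF_W(\Sigma)$ is equivariantly homotopic to the constant map $\phi_W$.
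\end{defi}

Pullbacks and suspensions of realizations are realizations. By Lemma \ref{anal}, the map $F_W(\Sigma)\to T_kF_W(\Sigma)$ is $4$-connected for $c=3$ and $5$-connected for $c=4$. So if $\dim B\leq4$, then realizations exist, and for $c=4$ they are unique up to equivariant homotopy.

\begin{prop}\label{zero}
Every realization of $\phi$ over $(\RP^2,\R\oplus L)$ has $\alpha=0$.
\end{prop}
\begin{proof}
Let $\Phi$ be such a realization. Let $B=\RP^2\times\RP^2$, with $\tilde B=S^2\times S^2$ and tautological line bundles $L_1$ and $L_2$. We produce two realizations over $(B,L_1\oplus\R\oplus L_2)$.

For the first one, pull $\Phi$ back from the second factor and suspend by $L_1$. By Lemma \ref{susp}(2) its class is $x^2\times\alpha(\Phi)$. For the second one, choose a realization over $(B,L_1\oplus L_2)$ and suspend by the trivial line bundle. By Lemma \ref{susp}(1) its class is zero. Both have $c=4$, so they are homotopic. Hence $x^2\times\alpha(\Phi)=0$, which means that $\alpha(\Phi)=0$.
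\end{proof}

\subsection{Proof of the main theorem}

Let $\phi\in T_k\emb(\Sigma,S^d)$ with $k\geq d+6$. Choose a realization $\Phi$ of $\phi$ over $(\RP^2,\R\oplus L)$.

In one fiber, approximate $p:C\to S^2$ by a smooth map, relative to the boundary. The preimage of a regular value is a framed submanifold of $S^n$ with boundary $\Sigma$. So $\Sigma$ bounds a parallelizable manifold. By \cite{KM} it is the standard sphere or the Kervaire sphere.

Suppose that $\Sigma$ is not diffeomorphic to $S^d$. Then it is the Kervaire sphere and it is exotic. Proposition \ref{rigid} gives $\alpha(\Phi)=x^2\neq0$, while Proposition \ref{zero} gives $\alpha(\Phi)=0$. This contradiction proves Theorem \ref{main}, and with it Theorem \ref{presheaf}. \qed

\begin{rmk}
We used that the Kervaire sphere is exotic only through Lemma \ref{inj}. In a dimension where it is standard, the suspended Brieskorn knot and the trivial knot are two smooth families for $S^d$ with different values of $\alpha$. Their normal invariants differ over a point.
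\end{rmk}

\end{document}
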